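\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{rmm}[subsection]{}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Q{\mathbb{Q}}
\newcommand\F{\mathbb{F}}
\newcommand\HH{\mathbb{H}}
\newcommand\G{\mathbf{G}}
\newcommand\cG{\mathcal{G}}
\newcommand\cO{\mathcal{O}}
\newcommand\cM{\mathcal{M}}
\newcommand\cR{\mathcal{R}}
\newcommand\cT{\mathcal{T}}
\newcommand\g{\mathfrak{g}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\ad{\operatorname{ad}}
\newcommand\End{\operatorname{End}}
\newcommand\Isom{\operatorname{Isom}}
\newcommand\tr{\operatorname{tr}}
\newcommand\vol{\operatorname{vol}}
\newcommand\dist{\operatorname{dist}}
\newcommand\disc{\operatorname{disc}}

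\begin{document}

\title[Totally geodesic hypersurfaces and $\lambda_1$]{Totally geodesic hypersurfaces and the spectrum of arithmetic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{First eigenvalue of the Laplacian, congruence lattice, minimal submanifold, strong approximation, Salem number}

\begin{abstract} We show that a closed minimal submanifold of dimension at least two in a compact congruence hyperbolic manifold lies in a totally geodesic submanifold of polynomially bounded volume, uniformly over all number fields. We deduce that in dimension at least three the spectral gap of Breuillard and Deroin for $2$-covers improves by a power of the volume, unless the cover is cut along a totally geodesic hypersurface, in which case we compute it asymptotically.
\end{abstract}

\maketitle

\section{introduction}

A Salem number is a real algebraic integer $\tau>1$ whose other conjugates lie in the closed unit disc, at least one of them on its boundary. Salem's conjecture predicts that these numbers stay away from $1$. By an observation of Sury \cite{sury}, it amounts to saying that closed geodesics on arithmetic hyperbolic surfaces cannot be arbitrarily short. Breuillard and Deroin \cite{BD} turned this into a statement about the first non-zero eigenvalue of the Laplacian:

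\begin{rmm}\label{bd} Salem's conjecture is equivalent to a bound $\lambda_1(M)\geq c/\vol(M)$ for the $2$-covers $M$ of all compact congruence hyperbolic $2$-orbifolds. In each dimension $n\geq 3$, this bound holds for the $2$-covers of all compact congruence hyperbolic manifolds.
\end{rmm}

In every dimension the order of magnitude $1/\vol$ is attained by cutting along a totally geodesic hypersurface. On a surface any cut can be straightened to a geodesic one, and this is how Salem numbers enter. In higher dimension a cut usually cannot be straightened, and one may ask which bottlenecks a cover can have, and which numbers take the place of the logarithms of Salem numbers. The goal of this paper is to answer these questions. Set
$$\kappa_n=4\Big(\int_\R\cosh^{1-n}t\,dt\Big)^{-1}.$$

\begin{theorem}\label{double} For every $n\geq3$ there are $\delta,V_0>0$ with the following property. Let $O$ be a compact congruence hyperbolic $n$-manifold of volume $V\geq V_0$, and let $M$ be a connected $2$-cover of $O$. Then either
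$$\lambda_1(M)\geq V^{-1+\delta},$$
or $M$ is obtained by cutting two copies of $O$ along an embedded totally geodesic hypersurface $S$ and regluing them crosswise, and
$$\big|\lambda_1(M)\,V-\kappa_n\vol(S)\big|\leq V^{-\delta}.$$
\end{theorem}

Hypersurfaces may be disconnected or one-sided. As in (\ref{bd}), the constants depend neither on the number field nor on the level.

There are only finitely many arithmetic hyperbolic $(n-1)$-manifolds below a given volume \cite{BP}. So the limit points of the numbers $\lambda_1(M)\vol(M)$ form a closed discrete subset of $(0,+\infty)$, bounded away from $0$. For $n=3$ we have $\kappa_3=2$, and the Gauss-Bonnet formula shows that small eigenvalues are quantized: in the second alternative
$$\lambda_1(M)\vol(M)=8\pi|\chi(S)|+O(V^{-\delta}).$$

The dichotomy extends to covers of any degree. Maximal arithmetic lattices are congruence, so every compact arithmetic manifold covers a congruence orbifold. Moreover only finitely many congruence $n$-orbifolds have volume less than $V_0$.

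\begin{theorem}\label{all} For every $n\geq3$ there are $\delta,V_0>0$ with the following property. Let $M$ be a compact connected hyperbolic $n$-manifold covering a congruence orbifold of volume $V\geq V_0$. Then either $M$ is separated by an embedded totally geodesic hypersurface, or
$$\lambda_1(M)\geq \frac{V^{1+\delta}}{\vol(M)^2}.$$
\end{theorem}

This should be compared with Schoen's bound $\lambda_1(M)\geq c_n/\vol(M)^2$, valid for all compact hyperbolic manifolds of dimension $n\geq3$ \cite{schoen}.

\bigskip

Both results come from a rigidity property of minimal submanifolds, which is our main theorem. By a \emph{minimal submanifold} we mean any non-zero stationary integral varifold, and by its volume we mean its mass. Branched minimal immersions and area minimizing cycles are included.

\begin{theorem}\label{main} For every $n\geq 3$ there is $C>0$ with the following property. Let $M$ be a compact hyperbolic $n$-manifold covering a congruence orbifold $\Gamma\backslash\HH^n$. Let $\Sigma$ be a minimal submanifold of $M$ of dimension at least $2$ and volume $A$. Then each connected component of the preimage of $\Sigma$ in $\HH^n$ lies in a totally geodesic subspace $H$ whose stabilizer $\Gamma_H$ in $\Gamma$ acts cocompactly on $H$, with
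$$\vol(\Gamma_H\backslash H)\leq(2+A)^C.$$
\end{theorem}

The case $H=\HH^n$ is allowed. Thus a minimal submanifold which lies in no proper totally geodesic submanifold has volume at least a fixed power of $V=\vol(\Gamma\backslash\HH^n)$, once $V$ is large. In particular:

\begin{rmm}\label{cor} Let $M$ and $V$ be as in Theorem \ref{all}. Every minimal hypersurface of $M$ of volume at most $V^\delta$ is totally geodesic and embedded. Every Zariski dense closed orientable surface subgroup of $\pi_1(M)$ has genus at least $V^\delta$.
\end{rmm}

One cannot replace $V$ by $\vol(M)$ here: by subgroup separability, a fixed quasi-Fuchsian surface in an arithmetic $3$-manifold lifts to covers of arbitrarily large degree.

\bigskip

Polynomial lower bounds of this kind were known along principal congruence towers over a fixed base, where they follow from the logarithmic growth of the injectivity radius; see Belolipetsky \cite{belo} and Guth-Lubotzky \cite{GL}. A general congruence manifold may have bounded injectivity radius and contain small totally geodesic submanifolds. When the field varies, the arithmetic Margulis lemma of Fr\c{a}czyk, Hurtado and Raimbault \cite{FHR}, which rests on Breuillard's height gap \cite{height}, controls the degree of the field. Belolipetsky and Hurtado \cite{BH} strengthened the height gap so as to involve the covolume, for maximal arithmetic subgroups of $PGL_2$. Recently Cheetham-West, Lee and Miller \cite{CLM} and Zevenbergen \cite{zev} proved that closed arithmetic $3$-manifolds of bounded fiber genus, or of bounded rank, fall into finitely many commensurability classes. Theorem \ref{main} bounds the discriminant and the level together, by a polynomial whose exponent is independent of the field. For other recent work on the spectrum of $2$-covers, see \cite{HP}.

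We do not prove Salem's conjecture. Our argument uses the exponential volume growth of minimal submanifolds of dimension at least $2$, and gives nothing for closed geodesics.

Section \ref{review} collects what we need about congruence lattices. In Section \ref{closing-sec} we bound the covolume of a congruence lattice having many short elements. The results above are deduced in Section \ref{min-sec}. Throughout, $c$ and $C$ denote positive constants depending only on $n$, which may change from line to line.

\section{Review on congruence lattices}\label{review}

In this section we fix notation and recall several estimates which are uniform in the number field. Here $n\geq2$ and all lattices are cocompact.

\subsection{Definitions}
A lattice $\Gamma\subset\Isom(\HH^n)$ is \emph{congruence} if it contains the image of a congruence subgroup of $\mathbf{H}(\Q)$, for some simply connected semisimple $\Q$-group $\mathbf{H}$ and some surjection $\mathbf{H}(\R)\to\Isom^+(\HH^n)$ with compact kernel. Discarding compact $\Q$-factors, we may take $\mathbf{H}=\operatorname{Res}_{k/\Q}\widetilde\G$, where $\widetilde\G$ is the simply connected cover of an absolutely simple adjoint group $\G$ over a number field $k\subset\C$. We put $d=[k:\Q]$, and write $\cO$ for the ring of integers and $D_k$ for the absolute discriminant.

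The group $\G$ is compact at all archimedean places but one, which is real if $n\neq3$ and complex if $n=3$. We call the one or two embeddings of $k$ at this place \emph{distinguished}.

Let $\widetilde\Gamma$ be the preimage of $\Gamma$ in $\widetilde\G(k)$, and let $\Gamma_0\subset\Gamma$ be the image of $\widetilde\Gamma$. The orientation preserving elements of $\Gamma$ lie in $\G(k)$, and the center of $\widetilde\G$ has exponent dividing $4$. So $\Gamma_0$ contains all eighth powers of elements of $\Gamma$.

For $x\in\HH^n$ we set
$$\Gamma(x,r)=\{\gamma\in\Gamma:\dist(x,\gamma x)\leq r\}.$$
A subgroup is called \emph{Zariski dense} if its real Zariski closure contains $\Isom^+(\HH^n)$.

The first fact is the uniform spectral gap (\cite{BS,clozel}, see also \cite[\S4]{BD}). The bound on the Cheeger constant $h$ follows from Buser's inequality \cite{buser}, applied to a torsion-free congruence cover.

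\begin{rmm}\label{gap} Every compact congruence $n$-orbifold $O$ satisfies $\lambda_1(O)\geq c$ and $h(O)\geq c$.
\end{rmm}

The second is the arithmetic Margulis lemma \cite{FHR}.

\begin{rmm}\label{margulis} For every $x$, the group generated by $\Gamma(x,cd)$ is virtually nilpotent.
\end{rmm}

The third is our substitute for Salem's conjecture.

\begin{rmm}\label{discrete} For every $x$, we have $|\Gamma(x,2)|\leq(2d)^C$.
\end{rmm}

Indeed, suppose that $\Ad\gamma$ is within $cd^{-2}$ of the identity, in the norm attached to $x$. Its eigenvalues are algebraic integers of degree at most $Cd$, whose conjugates over the compact places lie on the unit circle. If $c$ is small, they are roots of unity by Dobrowolski's theorem \cite{dob}. Their orders are at most $Cd^2$, so they equal $1$, and $\gamma=1$ since $\Gamma$ has no non-trivial unipotent element. Thus $\Gamma(x,2)$ is a $cd^{-2}$-separated subset of a fixed compact set.

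\subsection{Totally geodesic subspaces}\label{subspace}
An elementary subgroup of $\Gamma$ preserves a point or a geodesic line. A non-elementary one preserves the smallest totally geodesic subspace $H$ whose boundary contains its limit set, and its image in $\Isom(H)$ is Zariski dense \cite{CG}. We claim that \emph{the image of $\Gamma_H$ in $\Isom(H)$ is then a cocompact congruence lattice}.

To see this, let $\mathbf{L}\subset\mathbf{H}$ be the identity component of the Zariski closure of the stabilizer of $H$ in $\widetilde\Gamma$. It is a $\Q$-subgroup of an anisotropic group, hence reductive and anisotropic. Let $\mathbf{L}'$ be the simply connected cover of its derived group. Then $\mathbf{L}'(\R)$ maps onto $\Isom^+(H)$ with compact kernel, and some congruence subgroup of $\mathbf{L}'(\Q)$ maps into $\widetilde\Gamma$. This proves the claim.

\subsection{Euclidean lattices}\label{euclid}
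The covolume of a subgroup of a Euclidean lattice is always taken in its real span. We need the following bound. \emph{If $Y$ is a Euclidean lattice of rank $d$, all of whose non-zero subgroups have covolume at least $1$, then}
\begin{equation}\label{theta}
\sum_{y\in Y}e^{-|y|^2}\leq C^d .
\end{equation}

Suppose first that $Y$ is stable, meaning that in addition it has covolume $1$. Regev and Stephens-Davidowitz \cite[\S6]{RS} showed that its covering radius $\mu$ is at most $C\sqrt d$ times the maximal isotropic constant in dimension $\leq d$. The latter is bounded, by Klartag and Lehec \cite{KL}. For $z$ in the Voronoi cell and any vector $y$, we have $e^{-|y|^2}\leq e^{\mu^2}e^{-|y+z|^2/2}$. Integrating over $z$, we see that the sum of $e^{-|y|^2}$ over any translate of $Y$ is at most $e^{\mu^2}(2\pi)^{d/2}\leq C^d$.

In general, the successive quotients of the Harder-Narasimhan filtration of $Y$ are stable lattices dilated by factors at least $1$. Summing over one quotient at a time gives (\ref{theta}).

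\section{Short elements and the covolume}\label{closing-sec}

In this section we prove the arithmetic statement behind Theorem \ref{main}.

\begin{theorem}\label{closing} For every $n\geq2$ there is $C_*\geq1$ with the following property. Let $\Gamma$ be a cocompact congruence lattice in $\Isom(\HH^n)$, $x\in\HH^n$ and $R\geq1$. Suppose that $\Gamma(x,R)$ generates a Zariski dense subgroup, and that $|\Gamma(x,r)|\geq e^{r/3}$ for $R\leq r\leq C_*R$. Then $\vol(\Gamma\backslash\HH^n)\leq e^{C_*R}$.
\end{theorem}

\subsection{Strategy}
The statement is in the spirit of the closing lemma of Einsiedler, Margulis and Venkatesh \cite{EMV}, except that the lattice is not fixed. The proof is an effective version of Weisfeiler's strong approximation theorem \cite{weis}.

Zariski density alone would give the exponent $CdR$ for the discriminant, and we use exponential growth twice to do better. First, it yields so many small traces that they span a positive proportion of $k$, and this bounds the discriminant of the trace ring by $e^{CR}$. Away from a set of primes of total norm $e^{CR}$, the lattice is then as large as possible. Second, at the remaining primes the pigeonhole principle produces a short element close to the identity. The product formula prevents it from being too close, and this bounds the level.

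We omit $x$ from the notation. Only radii of the form $CR$ will be used, with constants that do not depend on $C_*$. At the end $C_*$ is chosen larger than all of them.

\subsection{Preliminaries}
By (\ref{margulis}) we have $d\leq CR$. Let $\g$ be the Lie algebra of $\G$, and $N=\dim_k\g$. For $g\in\Gamma_0$ put
$$t(g)=N\tr\Ad g\in\cO.$$
If $g\in\Gamma_0(r)$, then $|\sigma t(g)|\leq N^2e^r$ for distinguished embeddings $\sigma$, and $|\sigma t(g)|\leq N^2$ for the others. Similar bounds hold for the character of any fixed representation. Hence a polynomial of bounded degree, with bounded integer coefficients, in the traces of elements of $\Gamma_0(CR)$ has norm at most $e^{CR}$ in absolute value.

Let $\cG$ be the split adjoint group scheme over $\Z$ of the same type as $\G$. Larsen and Pink \cite[Theorem 0.5]{LP} provide a representation $\rho$ of $\cG$ with the following property. Let $\Phi$ be a finite subgroup of $\cG(\overline\F_p)$ such that every $\Phi$-invariant subspace of $\rho$ is $\cG$-invariant. Then $(\cG^F)^{der}\subset\Phi\subset\cG^F$ for some Frobenius map $F$. Adding to $\rho$ its twists by diagram automorphisms, we may assume that its character takes values in $k$ on $\G(k)$. Let $s$ be the dimension of the semisimple algebra spanned by $\rho(\cG(\C))$.

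A polynomial of bounded degree which vanishes on all words of a certain bounded length in $\Gamma(R)$ vanishes on the group they generate. Indeed the spans of the corresponding evaluation functionals increase strictly with the length until they stabilize. Since eighth powers are Zariski dense, we can therefore find eighth powers $h_1,\ldots,h_{N^2},g_1,\ldots,g_s\in\Gamma_0(CR)$ with
$$\Delta=\det\big(\tr\Ad(h_ih_j)\big)\neq0,\qquad \Delta'=\det\big(\tr\rho(g_ig_j)\big)\neq0.$$
These are elements of $\cO$ of norm at most $e^{CR}$ in absolute value, and the $\Ad h_i$ form a basis of $\End(\g)$. When $n=3$ we find in the same way an element of $\Gamma_0(CR)$ at which $t$ is not real.

The map $\gamma\mapsto(\gamma h_i\gamma^{-1})_i$ sends $\Gamma$ to $\Gamma_0^{N^2}$ and is at most two-to-one. The map $g\mapsto(t(gh_i))_i$ is injective on $\Gamma_0$. So the growth hypothesis gives
\begin{equation}\label{growth}
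|\Gamma_0(r)|\geq|t(\Gamma_0(r))|\geq e^{cr}\qquad\text{for }CR\leq r\leq C_*R.
\end{equation}

\subsection{The trace ring}
Let $B\subset\cO$ be the ring generated by $t(\Gamma_0)$. We show that $B$ is an order in $k$ and that
\begin{equation}\label{discB}|\disc B|\leq e^{CR}.\end{equation}
Fix $r=C_1R\geq d$ and put $\cT=t(\Gamma_0(r))$. By (\ref{growth}) we can take $C_1$ so large that $|\cT|$ exceeds the two quantities of the form $C^d$ which occur below. For $u\geq 0$, let $w_\sigma(u)=e^{-u}$ if $\sigma$ is distinguished, and $w_\sigma(u)=1$ otherwise.

\emph{The set $\cT$ generates the field $k$.} Otherwise some embedding $\sigma\neq\mathrm{id}$ fixes $\cT$ pointwise. It is not distinguished, because $\cT\not\subset\R$ when $n=3$. So all conjugates of all elements of $\cT$ are bounded by $N^2$. Distinct integers are $1$-separated for the sup norm on $k\otimes\R$, so $|\cT|\leq C^d$, a contradiction.

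\emph{The $\Q$-span $W$ of $\cT$ has dimension at least $cd$.} For the norm $\max_\sigma w_\sigma(r)|\sigma a|$, the set $\cT$ lies in the ball of radius $N^2$. It is $e^{-2r/d}$-separated by the product formula. Comparing volumes in $W\otimes\R$, we get
$$e^{cr}\leq|\cT|\leq(1+2N^2e^{2r/d})^{\dim W}\leq e^{Cr\dim W/d}.$$

\emph{Products of a bounded number of elements of $\cT$ span $k$.} We use the linear Kneser theorem \cite{HLX}: for non-zero subspaces $U,U'$ of $k$,
$$\dim UU'\geq\dim U+\dim U'-\dim k',$$
where $k'$ is the subfield stabilizing $UU'$. Suppose that $W^{j+1}\neq k$, and let $k'\neq k$ be its stabilizer. Since $W$ contains $1$ and generates $k$, we have $\dim Wk'\geq2\dim k'$. Taking $U=W^jk'$ and $U'=Wk'$, we obtain $\dim W^{j+1}\geq\dim W^j+\frac12\dim W$. Hence $W^j=k$ for some $j\leq C$, which we now fix.

Let $B_u$ denote $B$ with the Euclidean norm $(\sum_\sigma w_\sigma(u)^2|\sigma a|^2)^{1/2}$. Its covolume is at least $e^{-2u}|\disc B|^{1/2}$. The ball of radius $N^2\sqrt d$ in $B_r$ contains $\cT$, hence more than $C^d$ points. By (\ref{theta}), $B_r$ has a non-zero subgroup $Y$ of covolume less than $1$. Take $Y$ of minimal rank. Then every non-zero torsion-free quotient of $Y$ has covolume less than $1$.

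Enumerate the products of $j$ elements of $\cT$ as $b_1,b_2,\ldots$, and let $U_i$ be the $\Q$-span of $b_1Y+\cdots+b_iY$. These spaces exhaust $k$. Multiplication by $b_i$ maps $B_r$ to $B_{(j+1)r}$ with norm at most $N^{2j}$. It induces an injection, with finite cokernel, of a torsion-free quotient of $Y$ into $(B\cap U_i)/(B\cap U_{i-1})$. So this subquotient of $B_{(j+1)r}$ has covolume at most $N^{2j\dim(U_i/U_{i-1})}$. Multiplying over $i$, we find that $B_{(j+1)r}$ has covolume at most $N^{2jd}$. This proves (\ref{discB}).

Now $|\disc B|=D_k[\cO:B]^2$, and the conductor $\mathfrak f$ of $B$ has norm at most $[\cO:B]^2$ (see \cite{DD}). Thus $D_k$ and the norm of $\mathfrak f$ are at most $e^{CR}$.

\subsection{The group ring}
Let $\cR\subset\End(\g)$ be the $\Z$-span of $\Ad\Gamma_0$, and let $\cM=\cO\cR$. This is an order, and its dual for the trace form satisfies $\cM\subset\cM^\vee\subset\Delta^{-1}\cM$. The lattice $L=\{\xi\in\g:\ad\xi\in\cM\}$ is $\Gamma_0$-invariant, so $\cM\subset\End(L)\subset\cM^\vee$. We claim that
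\begin{equation}\label{ring}
\cR\supset\mathfrak c\End(L),\qquad\text{where }\mathfrak c=\Delta^{2N^2+1}\mathfrak f .
\end{equation}

We use Razmyslov's trace trick. Put $l=N^2$, and let $J\subset\cR$ be the additive group generated by the values on $\cR$ of the Capelli polynomial
$$\operatorname{Cap}(X;Z)=\sum_{\pi\in S_l}\operatorname{sgn}(\pi)\,Z_0X_{\pi(1)}Z_1\cdots X_{\pi(l)}Z_l .$$
This polynomial is multilinear and alternating in the $X_i$, which range over a space of dimension $l$. Left multiplication by $\Ad g$ on that space has trace $t(g)$. Therefore
$$t(g)\operatorname{Cap}(X;Z)=\sum_i\operatorname{Cap}(X_1,\ldots,(\Ad g)X_i,\ldots,X_l;Z),$$
and $J$ is a $B$-module. So $J\supset\mathfrak fJ=\mathfrak f\cdot\cO J$. Every matrix unit is a value of $\operatorname{Cap}$ on matrix units, and $\Delta\End(L)\subset\cM$. Working locally, we get $\cO J\supset\Delta^{2l+1}\End(L)$, which proves (\ref{ring}).

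We also need the discriminant of $L$ for the Killing form. Recall that a compact subgroup of $\G(k_v)$, for $v$ finite, is carried into $\cG(\cO_E)$ by some isomorphism $\G_E\simeq\cG_E$ over a finite extension $E$ of $k_v$ \cite[Lemma 2.4]{larsen}. We apply this to the closure of $\Gamma_0$.

Let $m$ be a positive integer, depending only on $n$, which is divisible by the discriminant of the Killing form on $\operatorname{Lie}\cG$. We also require $m$ to be divisible by all primes up to a bound, depending on $n$, large enough for the next subsection. Let $\operatorname{pr}$ be the orthogonal projection of $\End(\g)$ onto $\ad\g$. Then $m\operatorname{pr}$ preserves $\End(\operatorname{Lie}\cG_{\cO_E})$, so $m\operatorname{pr}(\cM)\subset\cM^\vee$. As $\ad L$ is a direct summand of $\cM$,
$$\ad L^\vee=\operatorname{pr}(\cM^\vee)\subset\Delta^{-1}\operatorname{pr}(\cM)\subset(m\Delta^2)^{-1}\ad L.$$
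So $\disc L$ is an integral ideal of norm at most $e^{CR}$.

\subsection{Good places}
Let $K$ be the closure of $\widetilde\Gamma$ in the finite adelic points of $\widetilde\G$. Since $\Gamma$ is congruence, $K$ is compact and open, and $\widetilde\Gamma=\widetilde\G(k)\cap K$. Write $\F_v$ for the residue field at $v$ and $q_v$ for its order. Let $T_0$ be the set of places dividing $m\Delta\Delta'\mathfrak f$ or the different of $k$. Then $\prod_{v\in T_0}q_v\leq e^{CR}$.

Let $v\notin T_0$ lie over $p$. The order $\cM\otimes\cO_E$ has unit discriminant, so it equals $\End(\operatorname{Lie}\cG_{\cO_E})$, and $L\otimes\cO_E=\operatorname{Lie}\cG_{\cO_E}$. Thus the closure $\cG_v$ of $\G$ in $GL(L_v)$ is a semisimple group over $\cO_v$. The group $\widetilde\Gamma$ lies in the hyperspecial subgroup $P_v=\widetilde\cG_v(\cO_v)$. Let $S_v$ be the simple quotient of $\widetilde\cG_v(\F_v)$.

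\emph{The group $\widetilde\Gamma$ maps onto $S_v$.} The reductions of the $\rho(g_i)$ are linearly independent because $v\nmid\Delta'$. The span of $\rho(\cG(\overline\F_v))$ has dimension at most $s$, since points lift to characteristic zero. So the theorem of Larsen and Pink applies to the reduction $\Phi$ of $\Gamma_0$. As $p>3$, the group $\cG^F$ consists of the points of a form of $\cG$ over a finite field $\F_q$. This field contains the values of $t$ on $\Phi$, which generate $\F_v$ because $v\nmid\mathfrak f$. Hence $|\Phi|\geq cq_v^N$, and the image of $\widetilde\Gamma$ in $\widetilde\cG_v(\F_v)$ has index at most $C<p$. This group is generated by its $p$-elements, so the index is $1$.

\emph{The group $\widetilde\Gamma$ maps onto $S_v\times S_w$ for distinct $v,w\notin T_0$.} Otherwise its image is the graph of an isomorphism. For large $p$, such an isomorphism is composed of a field isomorphism and an isomorphism of algebraic groups \cite{steinberg}. The reductions of $t(g)$ at $v$ and at $w$ would then correspond under a fixed isomorphism $\F_v\to\F_w$. This is impossible, since $B$ maps onto $\F_v\times\F_w$.

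It follows that $K$ maps onto the product of the simple groups $S_v$. Since $v$ is unramified and $p$ is large, no proper closed subgroup of $P_v$ maps onto $S_v$ \cite{vasiu}. In other words the kernel is contained in the Frattini subgroup. So $K$ maps onto $P=\prod_{v\notin T_0}P_v$, and $K'=K\cap P$ is normal in $P$.

Let $T_1$ be the set of $v\notin T_0$ for which $K'$ has trivial image in $S_v$. For any other $v\notin T_0$, the group $[K',P_v]\subset K'\cap P_v$ maps onto $S_v$, so $P_v\subset K$. On the other hand $\prod_{v\in T_1}S_v$ is a quotient of $K/K'$, which is the projection of $K$ to the places in $T_0$. The kernel of the action of $K/K'$ on $\bigoplus_{v\in T_0}L\otimes\F_v$ is prosolvable and normal, so it dies in this quotient. Hence $\prod_{T_1}q_v\leq\prod_{T_1}|S_v|\leq\prod_{T_0}q_v^{N^2}$. With $T=T_0\cup T_1$, we conclude:
\begin{equation}\label{good}
K=K_T\times\prod_{v\notin T}P_v,\qquad\prod_{v\in T}q_v\leq e^{CR}.
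\end{equation}

\subsection{Bad places}
A subscript $T$ denotes the product of the completions at the places in $T$. Let $\varpi$ be the product of the rational primes below $T$, and let $b$ generate $\mathfrak c\cO_T$. The ring $\cO_T/\varpi\cO_T$ has at most $D_k\prod_Tq_v$ elements. So $\cM_T/\varpi^2b\cM_T$ has at most $e^{CR}$ elements. By (\ref{growth}) and the pigeonhole principle, there is $g\neq1$ in $\Gamma_0(CR)$ with $\Ad g\in1+\varpi^2b\cM_T$.

We can write $\Ad g=\exp(\ad a\xi)$, where $a\in\varpi^2b\cO_T$ and $\xi\in L_T$ is primitive at each place. Then $a$ divides all the numbers $t(gh_i)-t(h_i)$, and one of them is non-zero. Hence
$$|\cO_T/a\cO_T|\leq e^{CR}.$$

We claim that the closure of $\Ad\Gamma_0$ in $\cM_T$ contains $\exp(\ad abL_T)$. For $z\in\varpi^2\cO_T$ and $X,X'\in z\cM_T$, the power series give
$$\log(e^Xe^{X'})\equiv X+X'\mod\varpi^{-1}z^2\cM_T.$$
Let $\eta\in\varpi^iabL_T$ with $i\geq0$. By (\ref{ring}) and the primitivity of $\xi$, there are integers $n_\nu$ and elements $\gamma_\nu\in\Gamma_0$ such that
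$$\sum_\nu n_\nu\varpi^i\Ad(\gamma_\nu)a\xi\equiv\eta\mod\varpi^{i+1}abL_T.$$
Put $\gamma=\prod_\nu\gamma_\nu g^{n_\nu\varpi^i}\gamma_\nu^{-1}$. Apply the first congruence with $z=\varpi^ia$, noting that $\varpi^{-1}z^2\in\varpi^{i+1}ab\cO_T$. We find that $\Ad(\gamma)^{-1}\exp(\ad\eta)=\exp(\ad\eta')$ with $\eta'\in\varpi^{i+1}abL_T$. Iterating proves the claim.

\subsection{Proof of Theorem \ref{closing}}
At each place $v$, let $\mu_v$ be the Haar measure defined by the Killing form, both on $\widetilde\G(k_v)$ and on $\G(k_v)$. By the product formula, $D_k^{-N/2}\prod_v\mu_v$ is the Tamagawa measure of $\widetilde\G$, whose Tamagawa number is $1$ \cite{kottwitz}. The archimedean factors depend only on $n$. So
$$\vol(\Gamma\backslash\HH^n)\leq C^dD_k^{N/2}\,\mu_T(K_T)^{-1}\prod_{v\notin T}\mu_v(P_v)^{-1}.$$
For $v\notin T$ we have $\mu_v(P_v)=q_v^{-N}|\widetilde\cG_v(\F_v)|\geq(1-q_v^{-2})^n$, so the last product is at most $\zeta_k(2)^n\leq C^d$. The exponential map preserves measure on $abL_T$, so the previous subsection gives
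$$\mu_T(K_T)\geq|\cO_T/ab\cO_T|^{-N}\prod_{v\in T}|\disc L|_v^{1/2}\geq e^{-CR}.$$
Since $d\leq CR$ and $D_k\leq e^{CR}$, the theorem follows. \qed

\section{Minimal submanifolds and $\lambda_1$}\label{min-sec}

In this section we prove Theorem \ref{main}, and then deduce Theorems \ref{all} and \ref{double}.

\subsection{Minimal submanifolds and short elements}
Let $M=\Gamma'\backslash\HH^n$ with $\Gamma'\subset\Gamma$. Let $\Sigma$ be as in Theorem \ref{main}, and let $\widetilde\Sigma$ be the preimage of its support in $\HH^n$. Fix any number $a\geq\log(2+A)$.

Let $x\in\widetilde\Sigma$ and $r\geq2$. By the monotonicity formula \cite{anderson}, the mass of the lift of $\Sigma$ in the ball $B(x,r/2)$ is at least the volume of a totally geodesic ball of the same dimension and radius. This is at least $ce^{r/2}$. So there is $y\in B(x,r/2)$ which is sent into this ball by at least $ce^{r/2}/A$ elements of $\Gamma'$. All of them move $x$ by at most $r$, and hence
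$$|\Gamma(x,r)|\geq ce^{r/2}/A.$$

An elementary subgroup meets $\Gamma(x,r)$ in at most $(2d)^C(1+r)$ elements. This follows from (\ref{discrete}), after projecting $x$ to the invariant point or line. Comparing the two bounds at the radius given by (\ref{margulis}), we get $d\leq Ca$. Consequently there is $C_0$ such that, for all $x\in\widetilde\Sigma$ and $r\geq C_0a$, the set $\Gamma(x,r)$ generates a non-elementary group and
\begin{equation}\label{many}
|\Gamma(x,r)|\geq e^{r/3}\max_z|\Gamma(z,2)|.
\end{equation}
Let $H(x,r)$ be the subspace attached to this group in \S\ref{subspace}. It increases with $r$, and $H(\gamma x,r)=\gamma H(x,r)$.

\subsection{Proof of Theorem \ref{main}}\label{proofmain}
Let $Q$ be a large constant, and let $\ell(r)$ be the maximum of $\dim H(x,r)$ over $x\in\widetilde\Sigma$. This function is non-decreasing and takes fewer than $n$ values. So there is $r\in[C_0a,Q^nC_0a]$ with $\ell(r)=\ell(Qr)$. Choose $x_0$ realizing $\ell(r)$, and put
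$$H=H(x_0,r)=H(x_0,Qr).$$

The set $\Gamma(x_0,Qr)$ preserves $H$, and projection to $H$ does not increase displacements. The kernel of the action of $\Gamma_H$ on $H$ has at most $\max_z|\Gamma(z,2)|$ elements. Take $Q$ larger than the constants $C_*$ for all dimensions up to $n$. By \S\ref{subspace} and (\ref{many}), Theorem \ref{closing} applies with $R=r$ to the image of $\Gamma_H$ in $\Isom(H)$. Hence
\begin{equation}\label{volH}\vol(\Gamma_H\backslash H)\leq e^{C_*r}\leq e^{Ca}.\end{equation}

The number field of this congruence orbifold has degree at most $Cr$, by (\ref{margulis}). So its unit balls have volume at least $(Cr)^{-C}$, by (\ref{discrete}). By (\ref{gap}), balls grow at a definite exponential rate until they fill half of the orbifold. Its diameter is therefore at most $C_2r$, where $C_2$ does not depend on $Q$. It follows that, for any $x\in\HH^n$, the group $\Gamma_H$ is generated by elements moving $x$ by at most $2C_2r+1+2\dist(x,H)$. We take $Q\geq2C_2+5$.

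Now let $Z$ be the set of $x\in\widetilde\Sigma$ with $\dist(x,H)\leq2r$. For $x\in Z$ we have just seen that $H(x,Qr)\supset H$. Since $\ell(Qr)=\dim H$, we get
\begin{equation}\label{same}H(x,Qr)=H.\end{equation}
So $\Gamma(x,r)$ preserves $H$. By (\ref{many}), one of its elements $\gamma$ moves the projection of $x$ to $H$ by more than $2$. Writing $u=\dist(x,H)$, we have
$$\cosh r\geq\cosh\dist(x,\gamma x)\geq\cosh2\cosh^2u-\sinh^2u\geq\cosh 2u .$$
Thus $\dist(x,H)\leq r/2$. The same computation applies to $x_0$, so $x_0\in Z$.

We have shown that $Z$ is non-empty and lies at distance more than $r$ from $\widetilde\Sigma\setminus Z$. By (\ref{same}), an element $\gamma\in\Gamma'$ with $\gamma Z\cap Z\neq\emptyset$ preserves $H$. So $\Gamma'_H\backslash Z$ is identified with an open and closed part of the support of $\Sigma$. It therefore carries a compactly supported stationary varifold in $\Gamma'_H\backslash\HH^n$.

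The function $\dist(\cdot,H)^2$ is smooth and convex, and its Hessian is positive definite off $H$. The first variation along its gradient vanishes, and this forces $Z\subset H$. We conclude:

\begin{rmm}\label{piece} For every $a\geq\log(2+A)$, there is a totally geodesic subspace $H$ which meets $\widetilde\Sigma$ and satisfies $(\ref{volH})$, such that every point of $\widetilde\Sigma$ within distance $a$ of $H$ lies on $H$.
\end{rmm}

We remove the image of $Z$ from $\Sigma$ and repeat. The process stops, since by monotonicity each step removes a mass bounded below in terms of $M$. Taking $a=\log(2+A)$ proves Theorem \ref{main}. \qed

\subsection{Hypersurfaces and surface groups}
Suppose that $\Sigma$ is a hypersurface with $A\leq V^{\delta_0}$, where $V=\vol(\Gamma\backslash\HH^n)$ is large. Take $a=2\delta_0\log V$. If $\delta_0$ is small enough, (\ref{volH}) excludes $H=\HH^n$. So $H$ is a hyperplane, and $Z=H$ by the constancy theorem \cite{simon}. We conclude:

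\begin{rmm}\label{collar} There is $\delta_0>0$ such that, for $V$ large, every minimal hypersurface of $M$ of volume at most $V^{\delta_0}$ is supported on an embedded totally geodesic hypersurface, whose lifts to $\HH^n$ are at mutual distance more than $2\delta_0\log V$.
\end{rmm}

A surface subgroup of genus $g$ is represented by a branched minimal immersion \cite{SY}, of area at most $4\pi(g-1)$ by Gauss-Bonnet. By Theorem \ref{main}, the lifted disc lies in a subspace $H$ with $\vol(\Gamma_H\backslash H)\leq(4\pi g)^C$. The limit set of the subgroup lies in $\partial H$. If the subgroup is Zariski dense, then $H=\HH^n$. Together with (\ref{collar}), this proves (\ref{cor}).

\subsection{Small eigenvalues and minimal hypersurfaces}\label{small}
Let $p:M\to O=\Gamma\backslash\HH^n$ have degree $D$, and write $\lambda=\lambda_1(M)$. Let $\mathcal P$ be the infimum of the perimeters of sets $E\subset M$ such that $E$ and $M\setminus E$ both have volume at least $V/2$. We claim that if $\lambda\leq\lambda_1(O)/8$, then
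\begin{equation}\label{perim}
\mathcal P\leq\frac{13\,\lambda D^2V}{\sqrt{\lambda_1(O)}}.
\end{equation}
This is a version in degree $D$ of the Cheeger inequality for $2$-covers in \cite{BD}. We prove it by approximating an eigenfunction by a step function, as in \cite{KLLOT}.

Let $f$ be a first eigenfunction with $\|f\|_2^2=DV$. Order its values on the fibers of $p$ to get Lipschitz functions $f_1\leq\cdots\leq f_D$ on $O$. Their energies add up to $\lambda DV$. Let $a_1\leq\cdots\leq a_D$ be medians of these functions. A median differs from the mean by at most the standard deviation, so
\begin{equation}\label{step}
\sum_i\|f_i-a_i\|_2^2\leq\frac{2\lambda DV}{\lambda_1(O)}\leq\frac{DV}{4}.
\end{equation}
Since $f$ has mean zero, $\|f\|_2\leq\|f-\frac12(a_1+a_D)\|_2$. With (\ref{step}) this gives $a_D-a_1\geq1$. So the gaps $u_i=a_{i+1}-a_i$ satisfy $\sum u_i^2\geq1/D$.

Let $U_i\subset M$ be the set where $f$ lies in the open middle third of $[a_i,a_{i+1}]$. There $f$ is at distance at least $u_i/3$ from all the medians, so $\sum(u_i/3)^2\vol(U_i)$ is at most the left side of (\ref{step}). For $t$ in such a middle third, the set $\{f>t\}$ is admissible in the definition of $\mathcal P$. The co-area formula and Cauchy-Schwarz give
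$$\mathcal P\sum_i\frac{u_i^2}{9}\leq\sum_i\frac{u_i}{3}\int_{U_i}|\nabla f|\leq\Big(\frac{2\lambda DV}{\lambda_1(O)}\Big)^{1/2}(\lambda DV)^{1/2},$$
which proves (\ref{perim}).

The infimum $\mathcal P$ is attained by a set $E$ of finite perimeter. The function counting the points of $E$ in each fiber is integer valued, and has total variation at most $\mathcal P$ on $O$. So its $L^1$ distance to some integer is at most $\mathcal P/h(O)$. If $\mathcal P<h(O)V/2$, then $\vol(E)$ is at distance less than $V/2$ from $V\Z$. In that case neither volume constraint is an equality, so $E$ is stationary for all variations. Its boundary $\partial E$ is then a minimal hypersurface of volume $\mathcal P$.

\subsection{Proof of Theorem \ref{all}}
Take $\delta<\delta_0$, and suppose that $\lambda<V^{1+\delta}/\vol(M)^2=V^{\delta-1}D^{-2}$. For $V$ large, (\ref{gap}) and (\ref{perim}) give $\mathcal P\leq CV^\delta$. So $\partial E$ is a minimal hypersurface of volume at most $V^{\delta_0}$. By (\ref{collar}) it is embedded and totally geodesic, and it separates $M$. \qed

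\subsection{Proof of Theorem \ref{double}}
Now $O$ is a manifold and $D=2$. Put $\eta=\min(\delta_0,1/2n)$, $w=\eta\log V$ and $\delta=\eta/3$. Suppose that $\lambda<V^{\delta-1}$ and that $V$ is large.

We apply (\ref{collar}) in $O$ to the push-forward of $\partial E$. Its support $S$ is an embedded totally geodesic hypersurface, whose $w$-neighborhood is an embedded collar with metric $dt^2+\cosh^2t\,g_S$. Each component of $O\setminus S$ therefore has perimeter at most $Ce^{-w}$ times its volume. Since $h(O)\geq c$, there is only one component. So the cover is trivial over $O\setminus S$, the set $E$ is one of the two sheets, and the sheets are exchanged across every component of $S$. This is the required description of $M$. Moreover $A=\vol(S)=\mathcal P/2\leq CV^\delta$.

It remains to compute $\lambda$. Put $\kappa(s)=4(\int_{-s}^s\cosh^{1-n}t\,dt)^{-1}$, so that $\kappa_n\leq\kappa(s)\leq\kappa_n(1+Ce^{-s})$ for $s\geq1$. By Cauchy-Schwarz,
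\begin{equation}\label{oned}
\int_{-s}^s\varphi'(t)^2\cosh^{n-1}t\,dt\geq\frac{\kappa(s)}{4}\big(\varphi(s)-\varphi(-s)\big)^2,
\end{equation}
with equality when $\varphi'$ is proportional to $\cosh^{1-n}t$.

For the upper bound, take the odd function on $M$ which equals $\pm1$ on the two sheets outside the collars, and is extremal for (\ref{oned}) inside them. The collar in $O$ has volume at most $CAV^{1/2}$. So the Rayleigh quotient gives
\begin{equation}\label{upper}\lambda V\leq\kappa_nA(1+CV^{-\eta}).\end{equation}

For the lower bound, let $f$ be a first eigenfunction. It is odd, because $\lambda<\lambda_1(O)$. View its restriction to $E$ as a function on $O\setminus S$, normalized by $\int f^2=V$. By (\ref{upper}) its energy $\lambda V$ is at most $CA$.

The function $|f|$ is Lipschitz on $O$. By (\ref{gap}) it is within $C\sqrt A$ of its mean in $L^2$, and this mean is at most $1$. So the integral of $f^2$ over the $1$-neighborhood of $S$ is at most $CA$. Hence $f\cdot\min(1,\dist(\cdot,S))$ is a Lipschitz function on $O$ of energy at most $CA$, and it is within $C\sqrt A$ of $f$ in $L^2$. Using (\ref{gap}) again, we find a constant $\beta$ with
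$$\|f-\beta\|_2^2\leq CA,\qquad|\beta|\geq1-C\sqrt{A/V}.$$

Choose $s\in[w-1,w]$ such that the integral of $(f-\beta)^2$ over $\{\dist(\cdot,S)=s\}$ is at most $CA$. For $y\in S$, let $f_\pm(y)$ be the values of $f$ at the two points at distance $s$ along the normal at $y$. Then
$$\int_S(f_+-\beta)^2+(f_--\beta)^2\leq CAV^{-2\eta}.$$
A lift of this normal segment to $M$ has its ends in different sheets, and the eigenfunction takes the values $f_+$ and $-f_-$ there. So (\ref{oned}) gives
$$\lambda V\geq\frac{\kappa_n}{4}\int_S(f_++f_-)^2\geq\kappa_nA(1-CV^{-\eta}).$$
Together with (\ref{upper}), this yields $|\lambda V-\kappa_nA|\leq CV^{\delta-\eta}\leq V^{-\delta}$. \qed

\end{document}
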